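\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\A{\mathbb A}\def\C{\mathbb C}\def\QQ{\mathbb Q}\def\F{\mathbb F}
\def\q{\mathfrak q}\def\p{\mathfrak p}\def\O{\mathcal O}
\def\S{\mathcal S}\def\H{\mathcal H}\def\X{\mathcal X}
\def\eps{\varepsilon}
\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Theta correspondence and algebraic cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
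Bergeron, Millson and M{\oe}glin proved the Hodge conjecture in codimension $d<(n+1)/3$ for compact Shimura varieties attached to quadratic spaces of signature $(n,2)$. We treat the remaining range $(n+1)/3\le d<n/2$ asymptotically. In principal congruence covers of level prime to a fixed finite set of places, special cycles span all of $H^{2d}$ except for a proportion which decays like a power of the level. Hence the Hodge conjecture holds, up to a vanishing proportion, in every codimension other than $n/2$. The proof moves the problem to a split group by stable range theta lifts, and then counts $A$-parameters.
\end{abstract}

\maketitle

\section{Introduction}

We begin with the question that motivates this paper.

Let $F\neq\QQ$ be a totally real field. Let $V$ be a quadratic space over $F$, of signature $(n,2)$ at one real place and positive definite at the others. A small congruence subgroup of $O(V)$ defines a smooth projective variety $Y$ of dimension $n$. Definite subspaces of $V$ give algebraic cycles on $Y$ in every codimension, the special cycles. How much of the cohomology of $Y$ is algebraic? By Matsushima's formula this is a question on the automorphic spectrum of $O(V)$, a group which is far from being quasi-split.

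\subsection{Some results of Bergeron, Millson and M{\oe}glin}
It is proved in \cite{BMM} that for $3d<n+1$ the space $H^{d,d}(Y)$ is spanned by special cycles and their products with the Lefschetz class. This gives the Hodge conjecture in those codimensions; the non-compact case is in \cite{BLMM}. The bound on $d$ forces the $A$-parameter of a class to have a shape which guarantees that the class is a theta lift.

For $3d\ge n+1$ other shapes appear, and it is conjectured in \cite{BMM} that special cycles then fail to span $H^{d,d}(Y)$. The Hodge conjecture is open in this range. As far as we know, there has been no estimate for the size of the failure.

\subsection{An asymptotic form of the Hodge conjecture}
We show that the failure is negligible. Let $Y(\q)$ be the principal congruence cover of level $\q$, and let $Q$ be the norm of $\q$. For $(n+1)/3\le d<n/2$ we prove
\[
\frac{\dim\big(\text{algebraic classes in }H^{2d}(Y(\q))\big)}{\dim H^{2d}(Y(\q))}=1+O\big(Q^{1-d+\eps}\big).
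\]
The denominator is the whole Betti number. So the defects in the Hodge conjecture, in the Tate conjecture, and in the equality of numerical and homological equivalence are all of lower order. We do not prove these conjectures themselves, and we have nothing to say when $d=n/2$.

The closest quantitative work is that of Cossutta and Marshall \cite{CM}, who count the theta lifts in towers of level $\mathfrak c\p^k$. Their lower bound needs $n$ even and $n>4d-4$, which excludes our range, and they do not estimate the forms which are not theta lifts. Multiplicities have been bounded by endoscopy for unitary groups in \cite{MS,GG} and for $SO_5$ in \cite{EGG}.

\subsection{Idea of the proof}
We divide the $A$-parameters into two classes. For the first class, the method of \cite{BMM} shows that all the cohomology is algebraic. The second class, the exceptional parameters, has to be counted.

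For this we use the idea of Chen and Zou \cite{CZ1,CZ2}, which builds on Gan--Ichino \cite{GI} and J.-S. Li \cite{Li97}. A stable range theta lift carries the spectrum of $O(V)$ into that of a split group, where Arthur's multiplicity formula and M{\oe}glin's description of the local packets are available. This bounds the number of automorphic representations with a given parameter, and it bounds the ramification of the parameter.

A second device is to study a packet through the induced packet of a larger parameter (induced packets also appear in \cite{CZ1}). We apply it to $\phi\oplus\phi$, and obtain a uniform bound for fixed vectors in representations of $p$-adic orthogonal groups.

The plan of multiplying a count of parameters by a local bound is that of \cite{MS,EGG}. We learned the use of Ferrari's transfer theorem from \cite{GG}, and the use of Gelfand--Graev vectors for counting from \cite{AB}. Finally, the Betti number is bounded from below by the Rallis inner product formula, in the manner of \cite{Li92}, with test vectors whose matrix coefficients have compact support.

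The paper is arranged as follows. Section 2 states the results and Section 3 collects the known facts we need. Section 4 treats the non-exceptional parameters. The transfer to a split group is made in Section 5, and the exceptional parameters are counted in Section 6. Section 7 proves the lower bound, and Section 8 concludes.

\section{Statement of main results}

Let $v_0$ be the real place where $V$ is indefinite. Put
\[
G=O(V),\qquad m=\dim V=n+2,\qquad N=2\lfloor m/2\rfloor .
\]
Let $\nu$ be the number of positive roots of $SO_m$. Thus $\nu=N^2/4$ for odd $m$, and $\nu=N(N-2)/4$ for even $m$. Throughout, $d$ is an integer with $1\le d<n/2$, and
\[
b=m-1-2d\ \ge 2 .
\]
We write $\A$ for the adeles of $F$, $\psi_F$ for the standard additive character, and $\F_v$ for the residue field at $v$, of order $q_v$. The metaplectic double cover of $Sp_{2j}$ is $Mp_{2j}$.

\subsection{Special cycles}
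Let $K_\infty$ be a maximal compact subgroup of $G(F_\infty)$. A superscript $0$ denotes an identity component. For a neat compact open $K\subset G(\A_f)$ put
\[
X_K=G(F)\backslash G(\A)/K_\infty^0K .
\]
This is a finite union of smooth projective varieties $\Gamma\backslash D$, where $D$ is the domain of negative planes in $V_{v_0}$.

Let $V'\subset V$ be totally positive definite of dimension $i$. The planes orthogonal to $V'$ give a subvariety of $\Gamma\backslash D$ of codimension $i$, called a special cycle. Let $h$ be the Chern class of the Hodge line bundle. We denote by
\[
\SC^d(\Gamma\backslash D)\subset H^{2d}(\Gamma\backslash D,\C)
\]
the span of the classes $[Z]\cup h^{d-i}$, where $Z$ is special of codimension $i$ and $0\le i\le d$. Let $\SC^d(X_K)$ be the sum of these spaces over the components. They are preserved by pull-back and push-forward along $X_{K'}\to X_K$, and by right translation under $G(\A_f)\times K_\infty$.

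\subsection{Levels}
Fix a lattice $L\subset V$, and a finite set $S$ of finite places with the following properties.
\begin{itemize}
\item For $v\notin S$, the lattice $L_v$ is self-dual and $\psi_F$ is unramified. The residue characteristic is odd, and large enough for the theorems of Ferrari and Oi quoted below.
\item $G(\A_f)=G(F)\,G(F_S)\prod_{v\notin S}O(L_v)$.
\item $S$ contains a place $w\nmid2$ with $q_w>m$, at which $L$ is self-dual and $\psi_F$ is unramified. The set $S\setminus\{w\}$ generates the narrow class group.
\end{itemize}
Every sufficiently large $S$ will do. Let $K_v(l)$ be the kernel of $O(L_v)\to O(L_v/\p_v^l)$. For a compact open $K_S\subset G(F_S)$ and an ideal $\q=\prod\p_v^{l_v}$ prime to $S$, of norm $Q$, put
\[
K(\q)=K_S\prod_{v\notin S}K_v(l_v),\qquad Y(\q)=\big(G(F)\cap G(F_\infty)^0K(\q)\big)\backslash D .
\]
We take $K_S$ so small that $K(\q)$ is neat. Then $Y(\q)$ is a component of $X_{K(\q)}$. Implied constants may depend on $V,L,S,K_S$ and $\eps>0$, but never on $\q$. We often use that $C^{\#\{v\mid\q\}}\ll Q^\eps$ for a constant $C$.

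\subsection{$A$-parameters}
Every irreducible $\pi\subset L^2(G(F)\backslash G(\A))$ has an elliptic $A$-parameter
\[
\psi=\boxplus_i\ \tau_i\boxtimes S_{e_i},\qquad \sum_i k_ie_i=N,
\]
which is characterized by the Satake parameters at almost all places. Here $\tau_i$ is a self-dual cuspidal representation of $GL_{k_i}(\A)$, and $S_e$ is the $e$-dimensional irreducible representation of $SL_2(\C)$. See \cite{CZ2} for even $m$ and \cite{Is} for odd $m$. Matsushima's formula gives
\[
H^*(X_K)=\bigoplus_\psi H^*(X_K)[\psi].
\]
We call $\pi$ cohomological if it contributes to this sum for some $K$.

\begin{definition}
The parameter $\psi$ is \emph{exceptional} (for the given $d$) if $k_i\ge2$ and $e_i\ge b$ for some $i$.
\end{definition}

\begin{theorem}\label{exact}
If $\psi$ is not exceptional, then $H^{2d}(X_K)[\psi]\subset \SC^d(X_K)$.
\end{theorem}

Our main theorem is the following. Write $b_{2d}$ for the Betti number.

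\begin{theorem}\label{main}
Suppose that $(n+1)/3\le d<n/2$. For every sufficiently small $K_S$ and all $\q$ prime to $S$, we have
\begin{enumerate}
\item $b_{2d}(Y(\q))-\dim\SC^d(Y(\q))\ll Q^{md-d+1+\eps}$;
\item $b_{2d}(Y(\q))\gg Q^{md-\eps}$.
\end{enumerate}
Hence $\dim\SC^d(Y(\q))/b_{2d}(Y(\q))=1+O(Q^{1-d+\eps})$.
\end{theorem}

Note that $d\ge2$ in this range.

\begin{corollary}\label{cor}
Let $K_S$ be sufficiently small, and let $Q\to\infty$.
\begin{enumerate}
\item In every codimension $c\ne n/2$, the ratio of the dimension of the algebraic classes on $Y(\q)$ to the dimension of the rational Hodge classes tends to $1$.
\item Let $c=d$ or $n-d$, with $d$ as in Theorem \ref{main}. The same holds with Hodge classes replaced by $\ell$-adic Tate classes over $\overline\QQ$, for any $\ell$. Moreover the numerically trivial classes form a proportion $O(Q^{1-d+\eps})$ of the algebraic classes.
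\end{enumerate}
\end{corollary}

\begin{remark}
Like \cite{BMM} and \cite{CZ1}, we rely on Arthur's classification \cite{Ar}. After \cite{AGIKMS}, that work depends only on the twisted weighted fundamental lemma. Our results share this dependence.
\end{remark}

\section{Preparations}

This section recalls what we need at the real and at the finite places.

\subsection{Cohomological representations}
By \cite{VZ}, a unitary representation of $SO(n,2)^0$ with non-zero cohomology is attached to a Levi subgroup
\begin{equation}\label{levi}
\prod_iU(p_i,q_i)\times SO(p_0,q_0).
\end{equation}
Let $r$ be the complex dimension of the symmetric space of this subgroup. The cohomology is that of the compact dual, shifted by $n-r$. There are two cases.
\begin{itemize}
\item[(I)] $q_0=2$ and $r=p_0=n-2j$. For $j<n/2$ the representation depends only on $j$, and we call it $A_j$. In degree $2d$, with $2j\le 2d<n$, its cohomology is $h^{d-j}$ times its cohomology in degree $2j$.
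\item[(II)] $q_0=0$, and one of the factors is $U(r,1)$.
\end{itemize}
The $SO(n)\times SO(2)$-types of $A_j$ have highest weights
\begin{equation}\label{ktypes}
(2+a_1,\dots,2+a_j,0,\dots,0;\,c),\qquad a_i\ge0,\quad |c|\le\textstyle\sum a_i,\quad c\equiv\sum a_i\pmod 2 .
\end{equation}
The lowest type $\kappa_j$, with all $a_i=0$, occurs once. It carries the cohomology in degree $2j$.

\begin{lemma}\label{arch}
Let $\pi$ be cohomological, with parameter $\psi$.
\begin{enumerate}
\item At each real place, $\psi_v$ has the infinitesimal character of the trivial representation.
\item Suppose that $\psi$ is not exceptional and that $\pi$ contributes in a degree at most $2d$. Then $\psi$ has a summand $\chi\boxtimes S_{m-1-2j}$, with $\chi$ a quadratic character and $j\le d$. All its other summands have $e_i<b$. The restriction of $\pi_{v_0}$ to $SO(n,2)^0$ is a multiple of $A_j$.
\end{enumerate}
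\end{lemma}

\begin{proof}
We use the standard argument by stabilization; compare \cite{Ta19}. The group $SO(V)$ is anisotropic. So the stable trace formula and the stable multiplicity formula \cite[Theorem 4.1.2]{Ar} express the trace on the $\psi$-part of its spectrum as a linear combination of transfers of stable characters. These are the characters attached to the factorizations of $\psi$ through endoscopic groups. For even $m$ we use test functions invariant under the outer automorphisms. This gives (1).

By (1), and the Jacquet--Shalika bounds for the $\tau_i$,
\[
\psi_{v_0}=\bigoplus_i\delta_i\boxtimes S_{c_i}\ \oplus\ \psi_u .
\]
Here the $\delta_i$ are irreducible of dimension two. The part $\psi_u$ is zero, or a character times some $S_e$, with one more character added if $m$ is even. By \cite{AMR}, the stable characters at $v_0$ are those of Adams--Johnson. By \cite{AJ}, their transfers to $SO(n,2)$ are combinations of cohomological representations whose Levi subgroups \eqref{levi} satisfy $p_i+q_i=c_i$. By linear independence of characters, $\pi_{v_0}$ comes from one of these.

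In case (I), $\psi_u$ contains a character times $S_{r+1}$. In case (II), $\psi_{v_0}$ contains $\delta_i\boxtimes S_{r+1}$. Since $\pi$ contributes in a degree at most $2d$, we have $n-r\le 2d$, that is, $r+1\ge b$. So $\psi$ has a summand $\tau\boxtimes S_{r+1}$, and $\tau$ is a character because $\psi$ is not exceptional. This rules out case (II). Hence $r+1=m-1-2j$.

Any other summand with $k_i=1$ localizes into $\psi_u$, so it has $e_i=1$. The summands with $k_i\ge2$ have $e_i<b$ by assumption.
\end{proof}

\subsection{Local parameters}
Let $v$ be finite, and let $\pi$ be an irreducible representation of a general linear or quasi-split classical group over $F_v$. Restricting its $L$-parameter along $x\mapsto(x,\diag(|x|^{1/2},|x|^{-1/2}))$ gives a representation $\lambda(\pi)$ of the Weil group. It depends only on the supercuspidal support, and it is compatible with parabolic induction. For an $A$-parameter $\Psi$ we define $\lambda(\Psi)$ in the same way, using both copies of $SL_2$. We shall use three facts.

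\begin{itemize}
\item[(P1)] Let $\Psi$ be a localization of an elliptic parameter of a split symplectic or odd special orthogonal group. The packet $\Pi_\Psi$ is multiplicity free, and its size is bounded in terms of the rank. Every member $\pi$ has $\lambda(\pi)=\lambda(\Psi)$. If some member is spherical, it is the only such member and $\Psi$ is unramified. See \cite{Mo09,Mo11a}, the account in \cite[Section 4.1]{CZ1}, and \cite[Lemma 4.1.1]{Ta17}. For unbounded $\Psi$, the packet is obtained from a bounded one by irreducible parabolic induction \cite[Proposition 5.1]{Mo11b}.

\item[(P2)] The supercuspidal support of a local theta lift is obtained from that of the original representation as follows \cite{Ku}. One twists the general linear factors by a quadratic character, and adds or removes unramified twists of a quadratic character. One replaces the classical factor by its first non-zero lift. The parameter of that first lift differs from a quadratic twist of the original parameter by a summand $\chi\boxtimes S_l$ with $\chi^2=1$ \cite[Theorems 4.3 and 4.5]{AG}. In particular, in odd residue characteristic, theta lifts preserve the depth of $\lambda$.

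\item[(P3)] For $v\notin S$, the members of an $L$-packet of a split classical group have depth at most that of the parameter \cite{Oi}. For general linear groups the two depths are equal. Parabolic induction preserves depth \cite{MP}.
\end{itemize}

\section{Non-exceptional parameters}

Here we prove Theorem \ref{exact}. The argument is that of \cite{BMM}, with Lemma \ref{arch} in place of their bound on $d$.

Let $1\le j<n/2$. The Fock model for $O(n,2)\times Mp_{2j}(\mathbb R)$ is the space of polynomials on $(\C^n\oplus\C^2)\otimes\C^j$. Label $O(n)\times O(2)$-types by pairs of Young diagrams. We recall the following from \cite{Ho}; see also \cite{Pa}.
\begin{itemize}
\item A type occurs in the Fock model if and only if each diagram has at most $j$ rows. Its degree is the total number of boxes.
\item It occurs in the joint harmonics if and only if the two diagrams together have at most $j$ rows.
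\item Let $\mu$ be a type of minimal degree in an irreducible quotient $\pi$ of the Fock model. Then $\mu$ occurs in the joint harmonics. These harmonics generate the $\mu$-part of the maximal $\pi$-isotypic quotient under $\mathfrak{sp}_{2j}$.
\end{itemize}

The type $(2^j)\boxtimes1$ extends $\kappa_j$ and occurs exactly once in the joint harmonics. Its highest weight vector is the square of a $j\times j$ determinant in the positive variables. Let $\varphi_j$ be the corresponding $\kappa_j$-valued Schwartz function, tensored with Gaussians at the other real places. It has weight $m/2$ at every real place.

In the Fock model the Kudla--Millson form is a constant times $\bigwedge_{i\le j}\bigwedge_{\mu\le2}(\sum_\alpha z_{\alpha i}\,\omega_{\alpha\mu})$, where the $\omega_{\alpha\mu}$ are the invariant one-forms. Its value on the highest weight vector of $\kappa_j$ is that same squared determinant. So $\varphi_j$ is its $\kappa_j$-component. By \cite{KM}, every theta series built from the Kudla--Millson form is a closed form whose class lies in $\SC^j$.

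Let $\H_j(\pi)$ be the space of harmonic $2j$-forms of type $\kappa_j$ with coefficients in $\pi$.

\begin{lemma}\label{pairing}
Let $\pi$ be cohomological, with $\pi_{v_0}$ restricting to a multiple of $A_j$. If the theta lift of $\pi$ to $Mp_{2j}(\A)$ is non-zero, then $\H_j(\pi)$ is not orthogonal to $\SC^j$.
\end{lemma}

\begin{proof}
At a real place $v\ne v_0$, the character $\pi_v$ occurs in the Fock model and $j<m$. So it is trivial, and its isotypic space is generated by the Gaussian.

At $v_0$, every type of $\pi_{v_0}$ occurs in the Fock model. Since $n-j>j$, the $O(n)$-diagram of a type \eqref{ktypes} must be $(2+a_1,\dots,2+a_j)$. It has exactly $j$ rows and at least $2j$ boxes.

We claim that $(2^j)\boxtimes1$ occurs in $\pi_{v_0}$. If not, then $(2^j)\boxtimes\det$ occurs, and it has degree $2j+2$. A type of minimal degree lies in the joint harmonics, so its $O(2)$-part is trivial. By \eqref{ktypes} its $\sum a_i$ is even, and by assumption it is not zero. So its degree is at least $2j+2$. Thus $(2^j)\boxtimes\det$ also has minimal degree. This is impossible, because its diagrams have $j+2$ rows in all.

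Hence $(2^j)\boxtimes1$ occurs and has minimal degree. The theta integral therefore does not vanish identically when the archimedean Schwartz function is $\varphi_j$. That integral is the inner product of a Kudla--Millson theta series with an element of $\H_j(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We may assume that $H^{2d}(X_K)[\psi]\neq0$. Let $j$ and $\chi$ be given by Lemma \ref{arch}; they depend only on $\psi$. Then $H^{2d}(X_K)[\psi]=h^{d-j}H^{2j}(X_K)[\psi]$, so it suffices to treat degree $2j$. The case $j=0$ is trivial.

Pass to the limit over $K$; we can return to a given level by push-forward. The space $\SC^j$ is a $G(\A_f)$-submodule of a semisimple module, so it is the sum of its $\psi$-parts. It therefore suffices to show that its orthogonal complement in $H^{2j}[\psi]$ is zero. This complement is stable under $G(\A_f)\times K_\infty$. If it is not zero, it contains $\H_j(\pi)\ne0$ for some irreducible $\pi$ with parameter $\psi$.

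Consider the partial $L$-function
\[
L(s,\pi\times\chi)=\prod_i\prod_{t=1}^{e_i}L\Big(s+\frac{e_i+1}{2}-t,\ \tau_i\times\chi\Big).
\]
The summand $\chi\boxtimes S_{m-1-2j}$ gives a pole at $s=m/2-j$, and no pole further to the right. The other summands have $e_i<b\le m-1-2j$. So for $\operatorname{Re}s\ge m/2-j$ their factors are evaluated in the region of absolute convergence, and are finite and non-zero.

By \cite[Theorem 1.1]{GJS}, such a pole implies that $\pi\otimes\xi$ has a non-zero theta lift to $Mp_{2j}(\A)$, for some automorphic quadratic character $\xi$ of $G(\A)$. At a deep enough level, $\xi$ is a locally constant function on $X_K$. Multiplication by it preserves $\SC^j$. Thus $\H_j(\pi\otimes\xi)=\xi\,\H_j(\pi)$ is orthogonal to $\SC^j$, contrary to Lemma \ref{pairing}.
\end{proof}

\section{Transfer to a split group}

In this section we bound the contribution of one parameter, uniformly in the parameter.

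\subsection{Doubling a local parameter}

\begin{proposition}\label{local}
Let $v\notin S$ and $l\ge1$. Let $\pi$ be an irreducible representation of $G(F_v)$ with $\pi^{K_v(l)}\neq0$. Then
\[
\dim\pi^{K_v(l)}\le C_\eps\,q_v^{\,l(\nu+\eps)},
\]
with $C_\eps$ depending only on $m$ and $\eps$. Moreover $\lambda(\pi)$ has depth at most $l-1$.
\end{proposition}

\begin{proof}
We may work with $SO(V_v)$, which is unramified. For any unramified group, let $d_l(\pi)$ be the dimension of the vectors fixed by the principal congruence subgroup of level $l$. In this proof the implied constants do not depend on $v$ or $l$.

For a parabolic subgroup $P=MU$, Mackey theory gives
\begin{equation}\label{ind}
d_l(\Ind_P\sigma)\ll q_v^{\,l\dim U}d_l(\sigma).
\end{equation}
For supercuspidal representations of $GL_k$ one has
\begin{equation}\label{gl}
d_l(\sigma)\ll q_v^{\,l(k(k-1)/2+\eps)}
\end{equation}
by \cite[Lemma A.1]{MS}, which rests on Lapid's support theorem; see also \cite[Section 3.1]{DGM}. By \eqref{ind}, the bound \eqref{gl} holds for all irreducible representations of $GL_k$.

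Again by \eqref{ind}, and by (P3) for general linear groups, it suffices to treat a supercuspidal representation $\pi_0$ of an unramified special orthogonal group $G_0$. Let $\phi$ be its $L$-parameter, of dimension $N_0$. Let $\pi_\phi$ be the corresponding representation of $GL_{N_0}$, and let $\nu_0$ be the number of positive roots of $G_0$.

Let $\widetilde G$ be the split group $SO_{2N_0+1}$ or $SO_{2N_0}$, of the same parity as $G_0$. Then $G_0\times G_0$ is an unramified elliptic endoscopic group of $\widetilde G$, and
\[
\delta:=\tfrac12(\dim\widetilde G-2\dim G_0)=N_0^2/2 .
\]
The parameter $\phi\times\phi$ maps to $\phi\oplus\phi$. The packet of $\phi\oplus\phi$ consists of the constituents of $\Ind_P\pi_\phi$, where $P$ is a Siegel parabolic subgroup.

By Ferrari's theorem \cite[Th\'eor\`eme 3.2.3]{Fe}, the idempotent of the level $l$ subgroup of $\widetilde G$ transfers to $c\,q_v^{l\delta}$ times that of $G_0\times G_0$. Here $|c|$ is the ratio of the values of $|H(\F_v)|\,q_v^{-\dim H}$ for the two groups, so $|c|\gg1$. The endoscopic character identity \cite[Theorem 2.2.1]{Ar} gives
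\[
c\,q_v^{l\delta}\Big(\sum_{\pi'\in\Pi_\phi}d_l(\pi')\Big)^2=\sum_{\widetilde\pi\in\Pi_{\phi\oplus\phi}}\pm\, d_l(\widetilde\pi).
\]
In the even case, packets are taken modulo the outer automorphism, which fixes our test functions. As $\phi$ is tempered, the sum on the left carries no signs. Therefore
\[
q_v^{l\delta}\,d_l(\pi_0)^2\ll d_l(\Ind_P\pi_\phi).
\]

If $d_l(\pi_0)\ne0$, it follows that $d_l(\pi_\phi)\neq0$. So $\phi$ has depth at most $l-1$. By \eqref{ind} and \eqref{gl}, the right side is $\ll q_v^{l(\widetilde\nu+\eps)}$, where $\widetilde\nu$ is the number of positive roots of $\widetilde G$. Finally, $\widetilde\nu$ is $N_0^2$ in the odd case and $N_0^2-N_0$ in the even case. In both cases $\widetilde\nu-\delta=2\nu_0$.
\end{proof}

\subsection{The stable range lift}
Fix a finite set of infinitesimal characters and, for each $v\in S$, a finite set of representations of the inertia group. These sets are chosen in the next proof and do not depend on $\q$. We say that a cuspidal representation $\tau$ of $GL_k(\A)$ is \emph{of level $\q$} if the following hold.
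\begin{itemize}
\item The infinitesimal character of $\tau_\infty$ lies in the fixed set.
\item For $v\in S$, the restriction of $\lambda(\tau_v)$ to inertia lies in the fixed set.
\item For $v\notin S$, the component $\tau_v$ is unramified if $l_v=0$, and has depth at most $l_v-1$ otherwise.
\end{itemize}

\begin{proposition}\label{transfer}
If $H^*(X_{K(\q)})[\psi]\neq0$, then every $\tau_i$ in $\psi$ is of level $\q$. Moreover, uniformly in $\psi$,
\[
\dim H^*(X_{K(\q)})[\psi]\ll Q^{\nu+\eps}.
\]
\end{proposition}

\begin{proof}
If $m$ is even, we lift from $G$ to $G^\sharp=Sp_{2R}$, as in \cite{CZ1}. If $m$ is odd, we lift first to $Mp_{2R}$ and then to the split group $G^\sharp=SO_{2R'+1}$, as in \cite{GI}. Here $R>m$ and $R'>2R$ are fixed, so that each step is in the stable range. Write $\pi^\sharp=\otimes_v\pi_v^\sharp$ for the resulting abstract lift of $\pi$.

The local maps $\pi_v\mapsto\pi_v^\sharp$ are defined everywhere and are injective. Outside $S$ they preserve sphericity. By Li's inequality \cite{Li97}, the multiplicities in the discrete spectra satisfy
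\[
m_{disc}(\pi)\le m_{disc}(\pi^\sharp).
\]
The unramified correspondence identifies the parameter $\Psi$ of $\pi^\sharp$. It is a fixed quadratic twist of $\psi$, plus one or two fixed summands $\chi'\boxtimes S_e$. By Arthur's multiplicity formula for $G^\sharp$, the number $m_{disc}(\pi^\sharp)$ is at most the product over $v$ of the multiplicities of $\pi_v^\sharp$ in $\Pi_{\Psi_v}$.

Now let $\pi$ be cohomological, with parameter $\psi$ and with $K(\q)$-fixed vectors. Then $\pi_v^\sharp\in\Pi_{\Psi_v}$ for every $v$. We consider the places in turn.
\begin{itemize}
\item For real $v$, Lemma \ref{arch} leaves finitely many possibilities for $\Psi_v$.
\item For $v\in S$, the component $\pi_v$ lies in one of finitely many Bernstein components. By (P2) so does $\pi_v^\sharp$. By (P1) there are finitely many possibilities for $\lambda(\Psi_v)$ on inertia.
\item For $v\mid\q$, the depth of $\lambda(\Psi_v)$ is at most $l_v-1$, by Proposition \ref{local}, (P2) and (P1).
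\item For the remaining $v$, the component $\pi_v^\sharp$ is the unique spherical member of $\Pi_{\Psi_v}$, and $\Psi_v$ is unramified.
\end{itemize}
This proves the first assertion. It also gives, by (P1),
\[
\sum_\pi m_{disc}(\pi)\le\prod_{v\mid\infty}|\Pi_{\Psi_v}|\prod_{v\in S}|\Pi_{\Psi_v}|\prod_{v\mid\q}|\Pi_{\Psi_v}|\ll Q^\eps ,
\]
where the sum is over the isomorphism classes of such $\pi$, and packets are counted with multiplicity. For each $\pi$ we have $\dim\pi_f^{K(\q)}\ll Q^{\nu+\eps}$, by Proposition \ref{local} and Bernstein's uniform admissibility at the places of $S$. Matsushima's formula completes the proof.
\end{proof}

\section{Counting exceptional parameters}

We first count self-dual cuspidal representations, and then apply the count to the exceptional shapes. In the next two lemmas $G'$ is a split symplectic or odd special orthogonal group, with Borel subgroup $B=TU$.

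\subsection{Two lemmas}

\begin{lemma}\label{cusp}
Fix $K'=K'_S\prod_{v\notin S}G'(\O_v)$ and an irreducible unitary representation $\sigma_\infty$ of $G'(F_\infty)$. Let $\rho$ be a finite-dimensional unitary representation of $K'$, trivial on the principal congruence subgroup of level $\q$. Then
\[
\dim\Hom_{G'(F_\infty)\times K'}\big(\sigma_\infty\otimes\rho,\ L^2_{cusp}(G')\big)\ll Q^\eps\dim\rho .
\]
\end{lemma}

\begin{proof}
This is the usual proof of finite-dimensionality, with the level kept in view. Fix a non-zero vector of $\sigma_\infty$, finite under a maximal compact subgroup, and a function $\phi\in C_c^\infty$ which fixes it. Evaluating on this vector identifies the space in question with a space of $\rho^\vee$-valued cusp forms $f$ satisfying $f=f*\phi$. They live on finitely many fixed arithmetic quotients $\Gamma\backslash G'(F_\infty)$, which we cover by finitely many Siegel sets. Write a point of a Siegel set as $x=uak$, and let $\Omega$ be a large compact set.

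Suppose that $\alpha(a)>t$ for a simple root $\alpha$. Let $U_\alpha$ be the radical of the corresponding maximal parabolic subgroup. The form $f$ is invariant under a lattice in $U_\alpha(F_\infty)$ which has a fundamental domain of size $O(Q^C)$, and $f$ has mean zero over that domain. Conjugation by $x^{-1}$ moves the domain to within $O(Q^Ct^{-c})$ of the identity, for a fixed $c>0$. Since $f=f*\phi$, we get
\[
|f(x)|\ll Q^Ct^{-c}\int_\Omega|f(xy)|\,dy .
\]
Take $t=(2Q)^{C'}$ with $C'$ large. Then at least half of $\|f\|^2$ comes from the region where $\alpha(a)\le t$ for all $\alpha$.

Let $(f_i)$ be an orthonormal basis. Bessel's inequality, applied to the kernel of convolution by $\phi$, gives
\[
\sum_i|f_i(x)|^2\ll\dim\rho\cdot\#\{\gamma\in\Gamma:\ x^{-1}\gamma x\in\Omega\}\ll\dim\rho\cdot\delta_B(a).
\]
The last bound is the standard one on Siegel sets. The Haar measure is $\delta_B(a)^{-1}du\,da\,dk$. Integrating over the truncated region bounds the dimension by $\dim\rho$ times a power of $\log t$.
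\end{proof}

\begin{lemma}\label{whit}
Let $v\notin S$ and $l\ge1$. Let $\chi$ be a character of $U(F_v)$ which, on each simple root group, is trivial on $\p_v^l$ and not on $\p_v^{l-1}$. Let $J$ be the product of $U(\O_v)$ and the principal congruence subgroup of level $l$, and extend $\chi|_{U(\O_v)}$ to $J$ trivially on the latter. Then every irreducible $\chi$-generic representation of depth at most $l-1$ has a non-zero $(J,\chi)$-equivariant vector.
\end{lemma}

\begin{proof}
There is a non-zero Whittaker function $W$ fixed by a Moy--Prasad group $G'_{x,(l-1)+}$. After translating, we may assume that $W(1)\ne0$. Every point of the building is $U(F_v)$-conjugate to a point of the standard apartment. So we may also assume that $x$ lies in this apartment.

Take the point fixed by $G'(\O_v)$ as the origin. If $\alpha(x)>0$ for a simple root $\alpha$, then $W$ is fixed by the part $\p_v^{l-1}$ of that root group, which forces $W(1)=0$. So $\alpha(x)\le0$ for all positive roots. Hence $G'_{x,(l-1)+}$ contains the level $l$ subgroup $\overline B(l)$ of the opposite Borel subgroup. Since $J=U(\O_v)\overline B(l)$, the projection of $W$ to the $(J,\chi)$-isotypic space takes the value $W(1)\neq0$ at the identity.
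\end{proof}

\subsection{Self-dual representations}
Put $\beta(t)=t(t+2)/4$.

\begin{proposition}\label{count}
The number of self-dual cuspidal representations of $GL_k(\A)$ of level $\q$ is $\ll Q^{\beta(k)+\eps}$.
\end{proposition}

\begin{proof}
The central character $\omega_\tau$ is quadratic and unramified outside $S$ and $\q$. So there are $\ll Q^\eps$ choices for it, and this settles the case $k=1$. For $k\ge 2$, fix $\omega_\tau$ and define a generic elliptic parameter $\phi$ of a split group $G'$ by
\[
(\phi,G')=\begin{cases}
(\tau,\ SO_{k+1})&\tau\text{ symplectic},\\
(\tau\otimes\omega_\tau,\ Sp_{k-1})&k\text{ odd},\\
(\tau\boxplus\omega_\tau,\ Sp_k)&\tau\text{ orthogonal, }k\text{ even}.
\end{cases}
\]
Then $\phi$ determines $\tau$, and $\dim B\le\beta(k)$ in each case.

Choose $a\in F^\times$ with $v(a)=-l_v$ for all $v\notin S$. Use $x\mapsto\psi_F(ax)$ to define a Whittaker datum of $G'$. At each place, let $\sigma_v\in\Pi_{\phi_v}$ be the member attached to the trivial character. It is generic \cite[Proposition 8.3.2]{Ar}, and it is spherical for finite $v\notin S$ with $l_v=0$. By Arthur's multiplicity formula, $\sigma=\otimes\sigma_v$ lies in the discrete spectrum. It is cuspidal: a residual representation has a non-unitary general linear factor in its cuspidal support, whereas $\phi$ is a sum of unitary cuspidal representations.

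There are finitely many possibilities for $\sigma_\infty$. For $v\in S$, the restriction of $\lambda(\sigma_v)$ to inertia lies in a finite set. So $\sigma_v$ lies in one of finitely many Bernstein components, and it has a vector fixed by a subgroup $K'_v$ independent of $\q$ and $\tau$. For $v\mid\q$, the depth of $\sigma_v$ is at most $l_v-1$ by (P3), and Lemma \ref{whit} applies.

Thus $\sigma_f$ receives a non-zero $K'$-map from
\[
\rho=\bigotimes_{v\mid\q}\Ind_{J_v}^{G'(\O_v)}\chi_v ,
\]
which does not depend on $\tau$. Its dimension is at most $Q^{\dim B}$. Different $\phi$ give different $\sigma$, so Lemma \ref{cusp} finishes the proof.
\end{proof}

\subsection{The exceptional contribution}

\begin{proposition}\label{exc}
If $3d\ge n+1$, then
\[
\sum_{\psi\ \mathrm{exceptional}}\dim H^*(X_{K(\q)})[\psi]\ll Q^{md-d+1+\eps}.
\]
\end{proposition}

\begin{proof}
There are finitely many shapes $(k_i,e_i)_i$, so fix one. Choose a summand with $k\ge2$ and $e\ge b$, and put $x=ke$ and $N_1=N-x$. The function $\beta$ is increasing and superadditive. By Propositions \ref{transfer} and \ref{count}, this shape contributes $\ll Q^{md-g+\eps}$, where
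\[
g=md-\nu-\beta(k)-\beta(N_1).
\]
We must show that $\Delta:=2g-2(d-1)$ is non-negative. The hypothesis is equivalent to $m-1\ge3b$.

\underline{\emph{When $m$ is odd.}} Here $2d=N-b$, $b\geq 2$ and $N\ge3b$. Expanding gives
\[
\Delta=N_1(x-b-1)+\tfrac12x(x-2b)+2-\tfrac12k(k+2).
\]
\begin{itemize}
\item If $k=2$ and $e=b$, then $N_1\ge b$ and $\Delta\ge b(b-1)-2\ge0$.
\item If $k=2$ and $e>b$, then $\Delta\ge x-2>0$.
\item If $k\ge3$, then $x\ge2k$ and $x-2b\ge2(k-2)$. So $2\Delta\ge3k^2-10k+4>0$.
\end{itemize}

\underline{\emph{When $m$ is even.}} Here $2d=N-1-b$, $b\ge3$ and $N\ge3b+1$. Expanding gives
\[
\Delta=N_1(x-b-2)+\tfrac12x(x-2b-2)+b+3-\tfrac12k(k+2).
\]
\begin{itemize}
\item If $k=2$ and $e=b$, then $N_1\ge b+1$ and $\Delta\ge(b-3)(b+1)\ge0$.
\item If $k=2$ and $e>b$, then $\Delta\ge b-1>0$.
\item If $k\ge3$, then $x\ge3k$ and $x-2b-2\ge3k-8$. So $\Delta\ge4k^2-13k+6>0$.\qedhere
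\end{itemize}
\end{proof}

\section{A lower bound}

This section is devoted to the following statement, which holds for all $1\le d<n/2$.

\begin{proposition}\label{lower}
There is a choice of $K_S$ for which $b_{2d}(X_{K(\q)})\gg Q^{md}$.
\end{proposition}

Let $W=X\oplus X^*$ be the symplectic space of dimension $2d$. Let $\omega$ be the Weil representation of $G\times Mp_{2d}$ on Schwartz functions on $V^d$. For a subgroup of $Sp_{2d}$, we use the same letter for its inverse image in $Mp_{2d}$.

\subsection{Test vectors}
At each finite place we choose a compact open $K'_v\subset Sp_{2d}(F_v)$ and a non-zero finite-dimensional $K'_v$-stable space $\S_v$ of Schwartz functions. For $v\notin S$ prime to $\q$, we take $Sp_{2d}(\O_v)$ and the line spanned by the characteristic function of $L_v^d$. At the other places we shall arrange that
\begin{equation}\label{support}
\langle\omega(g)\varphi,\varphi'\rangle=0\qquad\text{for }\varphi,\varphi'\in\S_v\text{ and }g\notin K'_v .
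\end{equation}

\underline{\emph{When $v\mid\q$.}} Put $l=l_v$ and $\Lambda=\p_v^lX_{\O_v}\oplus X^*_{\O_v}$, and let $K'_v$ be the stabilizer of $\Lambda$. Let $\S_v^{all}$ be the space of functions on $(L_v/\p_v^lL_v)^d$, extended by zero. It is the space fixed by $L_v\otimes\Lambda$ in the Heisenberg representation. So it is stable under $K'_v$, and $K_v(l)$ acts trivially on it.

Each line in $\Lambda/\p_v\Lambda$, spanned by $z$ say, defines the subspace fixed by $L_v\otimes(\Lambda+\p_v^{-1}z)$. The group $K'_v$ permutes these subspaces transitively. One of them consists of the functions supported on $\{y_1\in\p_vL_v\}$, so each has dimension $q_v^{-m}\dim\S_v^{all}$. Let $\S_v$ be the orthogonal complement of their sum. There are fewer than $q_v^{2d}$ lines, and $m-2d\ge3$. Hence
\begin{equation}\label{dimS}
\dim\S_v\ge(1-q_v^{-3})\,q_v^{\,lmd}.
\end{equation}

To prove \eqref{support}, use the Cartan decomposition. We may assume that $g$ is diagonal, and that $\omega(g)\varphi(y)$ is a multiple of $\varphi(\varpi^{-t_1}y_1,\dots,\varpi^{-t_d}y_d)$ with $t_1>0$ and all $t_i\ge0$. The projection of this function to $\S_v^{all}$ is supported on $\{y_1\in\p_vL_v\}$. So it is orthogonal to $\S_v$.

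\underline{\emph{When $v=w$.}} Make the same construction with $l=1$. Then $\S_w^{all}$ is the Weil representation of $Sp_{2d}(\F_w)$. Choose characters $\mu_1,\dots,\mu_d$ of $\F_w^\times$ such that the $2d$ characters $\mu_i^{\pm1}$ are distinct. The principal series $I(\mu)$ of $Sp_{2d}(\F_w)$ is irreducible.

The space $L_w/\p_wL_w$ has totally isotropic subspaces of dimension $d$. The functions supported on bases of such subspaces are fixed by the Siegel unipotent radical, and they form a multiple of the regular representation of $GL_d(\F_w)$. So $I(\mu)$ occurs in $\S^{all}_w$.

The functions supported on $\{y_1=0\}$ are fixed by the radical of the parabolic subgroup stabilizing a line. The $GL_1$-factor acts on them by a character of order at most two. So $I(\mu)$ does not occur in the span of their translates. We take for $\S_w$ a copy of $I(\mu)$. It lies in the orthogonal complement considered above, so \eqref{support} holds.

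\underline{\emph{When $v\in S\setminus\{w\}$.}} We claim that $K'_v$ may be taken as small as we wish. Let $\varphi_0\ne0$ be fixed by a lattice $A\subset V_v\otimes W_v$ in the Heisenberg representation. Since $m\ge2d$, there is a surjective $z\in\Hom(V_v,W_v)=V_v\otimes W_v$. Let $\varphi$ be the Heisenberg translate of $\varphi_0$ by $tz$, with $t\in F_v^\times$.

The vector $\omega(g)\varphi_0$ is fixed by $gA$. So if $\langle\omega(g)\varphi,\varphi\rangle\ne0$, then
\[
t(gz-z)\in(A\cap gA)^\perp=A^\perp+gA^\perp .
\]
This gives $\|g-1\|\le C|t|^{-1}\|g\|$. For large $|t|$, it forces $g$ into any prescribed compact open subgroup $K'_v$. We let $\S_v$ be the span of $\omega(K'_v)\varphi$.

Put $K'=\prod K'_v$ and $\S=\bigotimes\S_v$. The choices at $S$ do not depend on $\q$. We take $K_S$ small enough to act trivially on them. Then $K(\q)$ acts trivially on $\S$, and $\dim\S\gg Q^{md}$ by \eqref{dimS}.

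\subsection{Holomorphic cusp forms}
Let $\X$ be the space of square-integrable functions
\[
f:Sp_{2d}(F)\backslash Mp_{2d}(\A)\longrightarrow\S^*
\]
which are holomorphic of parallel weight $m/2$, and satisfy $f(gk)=f(g)\circ\omega(k)$ for $k\in K'$. The weight exceeds $d$. So, by the classical criterion of Satake, these forms are cuspidal. At each real place they generate a holomorphic discrete series.

\begin{lemma}\label{horm}
If the groups $K'_v$ for $v\in S\setminus\{w\}$ are small enough, independently of $\q$, then $\dim\X\ge\dim\S$.
\end{lemma}

\begin{proof}
Put $\Gamma'=Sp_{2d}(F)\cap K'$. Let $M$ be the quotient by $\Gamma'$ of the product $\mathbb H$ of Siegel half spaces.

Choose a totally positive $a\in F^\times$ with valuation $l_v$ at $v\notin S$, valuation $1$ at $w$, and bounded valuation at the other places of $S$. The similitude $\diag(a,1)$ is an isometry of $\mathbb H$. It conjugates $\Gamma'$ into a principal congruence subgroup of $Sp_{2d}(\O_F)$, whose level is as deep as we like. So $M$ is a complete K\"ahler manifold, with a point of injectivity radius at least $2r$. Here $r$ is as large as we like, independently of $\q$.

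By strong approximation, $\X$ is the space of $L^2$ holomorphic sections of a Hermitian bundle $E$ on $M$. Locally $E$ is the tensor product of the line bundle of weight $m/2$ and a flat unitary bundle with fibre $\S^*$. The canonical bundle $K_M$ has weight $d+1$. So the curvature of $E\otimes K_M^{-1}$ is the K\"ahler form times the identity, times a fixed positive multiple of $m/2-d-1>0$. By H\"ormander's estimate \cite{De}, every $\bar\partial$-closed $L^2$ form $\eta$ of type $(0,1)$ with values in $E$ equals $\bar\partial s$, with $\|s\|\le C\|\eta\|$. The constant $C$ depends only on $m$, $d$ and $F$.

Since $m/2>d$, there is a non-zero $L^2$ holomorphic section $s_0$ of weight $m/2$ on $\mathbb H$. Centre it at our point, and multiply it by a cut-off function $\chi_r$ which is $1$ on the ball of radius $r/2$, vanishes outside the ball of radius $r$, and has gradient $O(1/r)$. For $u\in\S^*$, the section $s_u=\chi_rs_0\otimes u$ descends to $M$, and $\|\bar\partial s_u\|\ll r^{-1}\|s_u\|$. For large $r$, the distance from $s_u$ to $\X$ is therefore less than $\|s_u\|$ whenever $u\ne0$. So orthogonal projection to $\X$ is injective on these sections.
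\end{proof}

\begin{lemma}\label{generic}
Let $\sigma$ be an irreducible cuspidal representation contributing to $\X$. Its partial standard $L$-function, twisted by any quadratic character, is finite and non-zero at real $s>1$.
\end{lemma}

\begin{proof}
The component $\sigma_w$ contains $I(\mu)$. By the theory of depth zero types, it is a subquotient of a principal series whose characters restrict on the units to the $\mu_i^{\pm1}$, up to a common quadratic twist. See \cite{MP}, and \cite{HW} for the metaplectic group.

Let $\psi_0$ be the $A$-parameter of $\sigma$. It is given by \cite{Ar} for even $m$, and by \cite[Theorem 1.1]{GI} for odd $m$. Apply (P1), for odd $m$ after a stable range lift and (P2). We find that $\lambda(\psi_{0,w})$ contains $2d$ distinct characters of inertia, each exactly once. Its dimension is at most $2d+1$. A summand $\tau\boxtimes S_e$ with $e\ge2$ would give repeated constituents. So $\psi_0$ is a sum of unitary cuspidal representations, and the Euler product converges absolutely for $s>1$.
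\end{proof}

\subsection{The inner product}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $(\varphi^{(i)})$ be an orthonormal basis of $\S$. For $f\in\X$ put $f_i(g')=f(g')(\varphi^{(i)})$ and
\[
\vartheta(f)(g)=\sum_i\int_{Sp_{2d}(F)\backslash Mp_{2d}(\A)}\theta\big(g,g';\varphi_d\otimes\varphi^{(i)}\big)\,\overline{f_i(g')}\,dg' ,
\]
where $\varphi_d$ is the archimedean function of Section 4. This is a $2d$-form of type $\kappa_d$ on $X_{K(\q)}$. By the correspondence of infinitesimal characters \cite{Pr}, it has the infinitesimal character of the trivial representation. So it is harmonic, by Kuga's lemma. In view of Lemma \ref{horm}, it suffices to prove that $\vartheta$ is injective.

Decompose $\X=\bigoplus\X_\sigma$ orthogonally, according to irreducible cuspidal representations. Since $V$ is anisotropic and $m>2d+1$, we may apply the Rallis inner product formula \cite{Li92,GQT} at $s_0=b/2$. It shows that the spaces $\vartheta(\X_\sigma)$ are mutually orthogonal. Let $\Sigma$ consist of the real places, the places of $S$ and the divisors of $\q$. For $f\in\X_\sigma$ the formula gives
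\[
\|\vartheta(f)\|^2=c\,L^\Sigma\big(s_0+\tfrac12,\sigma\times\chi_V\big)\sum_{i,i'}\int_{Mp_{2d}(F_\Sigma)}\big\langle\omega(g')(\varphi_d\otimes\varphi^{(i)}),\varphi_d\otimes\varphi^{(i')}\big\rangle\,\overline{\langle\sigma(g')f_i,f_{i'}\rangle}\,dg' .
\]
Here $\chi_V$ is the discriminant character. The constant $c\neq0$ includes the inverses of abelian $L$-values at points larger than $1$. The $L$-value is non-zero by Lemma \ref{generic}, since $s_0+\frac12\ge\frac32$.

At the finite places of $\Sigma$, the integral is over $K'_v$, by \eqref{support}. The tensor $\sum_i\varphi^{(i)}\otimes\overline{f_i}$ is $K'$-invariant. So these places contribute a positive multiple of $\|f\|^2$.

At a real place, both matrix coefficients transform on each side by the same character of the maximal compact subgroup. On the split torus, with coordinates $t_1,\dots,t_d$, a lowest weight vector of scalar weight $k$ has coefficient $\prod(\cosh t_i)^{-k}$. At $v\neq v_0$ both vectors are of this kind, with $k=m/2$. At $v_0$, each component of $\varphi_d$ is the product of a lowest weight vector of weight $n/2+2$ and a highest weight vector of weight $-1$. So the integrand is a positive multiple of $\prod(\cosh t_i)^{-m}$ or of $\prod(\cosh t_i)^{-m-2}$. The integral converges because $m>2d$, and it is positive.

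Hence $\vartheta(f)\ne0$ for $f\neq0$.
\end{proof}

\section{Completion of the proof}

It remains to pass from $X_{K(\q)}$ to its component $Y(\q)$.

\begin{proof}[Proof of Theorem \ref{main}]
The quotient $H^{2d}/\SC^d$ for $Y(\q)$ is a direct summand of the same quotient for $X_{K(\q)}$. So (1) follows from Theorem \ref{exact} and Proposition \ref{exc}.

For (2), let $K_S^1$ be the group given by Proposition \ref{lower}, and let $K^1(\q)$ be the corresponding level. By strong approximation for the spin group, the components of $X_{K^1(\q)}$ are distinguished by the determinant and the spinor norm. Their number is therefore $\ll4^{\#\{v\mid\q\}}\ll Q^\eps$. So some component has $b_{2d}\gg Q^{md-\eps}$.

Choose representatives $g_1,\dots,g_t\in G(F_S)$ for $G(F)\backslash G(\A_f)/K^1(1)$. The group $K^1(\q)$ is normal in $K^1(1)$. So every component is the quotient of $D$ by one of the groups
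\[
G(F)\cap G(F_\infty)^0\,g_iK^1(\q)g_i^{-1}.
\]
If $K_S\subset\bigcap_ig_iK_S^1g_i^{-1}$, then $Y(\q)$ is a finite cover of each component. Betti numbers do not decrease in finite covers, and (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\rho_c$ be the dimension of the algebraic classes of codimension $c$. For $d<n/2$, the hard Lefschetz theorem gives $b_{2n-2d}=b_{2d}$ and $\rho_{n-d}\ge\rho_d$. It also identifies the Hodge classes in the two degrees. So for $3d<n+1$, the ratio in (1) equals $1$ in codimensions $d$ and $n-d$, by \cite{BMM}.

For the other $d<n/2$, Theorem \ref{main} gives $\rho_c/b_{2c}=1+O(Q^{1-d+\eps})$ for $c=d$ and $c=n-d$. The dimensions of the Hodge classes and of the Tate classes both lie between $\rho_c$ and $b_{2c}$. By Poincar\'e duality, the numerically trivial classes of codimension $c$ have dimension at most $b_{2c}-\rho_{n-c}$.
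\end{proof}

\subsection{Summary}
In every degree $2d<n$, the cohomology attached to non-exceptional parameters is algebraic. In the range left open by \cite{BMM}, the exceptional parameters carry a proportion $O(Q^{1-d+\eps})$ of the cohomology of $Y(\q)$.

Three things remain open. We do not know whether the rational Hodge classes attached to exceptional parameters are algebraic. The middle codimension is not covered, since there $b=1$ and the parameter need not have a character as a summand. Finally, the level is not allowed to grow at the places of $S$, where the theorems of Ferrari and Oi need not apply.

\end{document}
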